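# A priori bounds and MLC for all primitive combinatorics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every primitive renormalization of $z^d+c$ has modulus bounded below by a constant depending only on $d$. We deduce that primitive copies of the Mandelbrot set shrink uniformly as the period grows. Hence the Mandelbrot set is locally connected at every parameter with infinitely many primitive renormalizations.

## 1. Introduction

Let $f=f_c=z^d+c$. A *renormalization* of period $q\ge2$ is a polynomial-like restriction $f^q:U\to V$ of degree $d$, with $0\in U$ and connected filled Julia set $K$. It is *primitive* if $K,f(K),\dots,f^{q-1}(K)$ are pairwise disjoint. Lower bounds on $\operatorname{mod}(V\setminus\overline U)$ are called *a priori bounds*. They are the main tool for the MLC conjecture, which says that the Mandelbrot set $\mathcal M$ is locally connected.

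**Previous results.** Yoccoz proved MLC at parameters that are not infinitely renormalizable [H]. For real maps, a priori bounds go back to Sullivan; see [LvS]. For complex quadratic maps, bounds and MLC are known for:

- high type in finitely many truncated secondary limbs (Lyubich [L1]);
- bounded primitive type (Kahn [K]);
- primitive types staying away from the main molecule (Kahn–Lyubich [KL1, KL2]);
- all bounded types (Dudko–Lyubich [DL1]);
- "parabolically bounded" primitive types (Kahn–Kapiamba–Lyubich [KKL], following [KL3]).

Some further satellite cases of MLC are treated in [CS, DL2]. The general near-parabolic, near-neutral and virtually satellite primitive types are listed as open in [KKL]; see also [Du]. Moreover, the passage from bounds to MLC in [L1, KKL] needs an extra combinatorial hypothesis.

In the other direction, Blokh, Levin, Oversteegen and Timorin [BLOT] proved that a satellite renormalization of relative period $s$ has modulus $O(1/\log s)$.

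**New results.** We remove all combinatorial hypotheses in the primitive case.

**Theorem A.** *For each $d\ge2$ there is $\mu_*>0$ with the following property. Every primitive renormalization of $z^d+c$, of any period $q$, has a representative $f^q:U\to V$ with $\operatorname{mod}(V\setminus\overline U)\ge\mu_*$. The disks $f(U),\dots,f^q(U)=V$ can be taken to have disjoint closures.*

**Theorem B.** *There is a sequence $\delta_q\to0$ such that every primitive copy of $\mathcal M$ of period $q$ has diameter at most $\delta_q$.*

**Corollary C.** *If $z^2+c$ has infinitely many primitive renormalizations, then $\mathcal M$ is locally connected at $c$, and the Julia set is locally connected. Hence MLC can fail only at infinitely renormalizable parameters whose renormalizations are eventually all satellite, with unbounded relative periods.*

We do not treat these remaining parameters. By [BLOT], they have no a priori bounds.

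**Method and credit.** The proof in [BLOT] has two steps. A static area-packing inequality singles out a good place on the cycle of small Julia sets. The dynamics then transports this information around the cycle, losing only the degree, whatever the period. We use the same kind of transport in proving a lower bound. Our proof also has a packing step, with hyperbolic rather than Euclidean area, which makes most places good.

Hyperbolic area of complements of finite sets was recently used by Ye [Y] to reprove Sullivan's theorem, and Drach [Dr] gave a hyperbolic area proof of the Covering Lemma. The study of wide arcs between small Julia sets, and of how they break under pullback, is due to Kahn [K]. Lemma 1 is a form of the thin–thick decomposition of [KL3], written with Basmajian's shadows [B].

## 2. The complement of $q$ continua

Let $K_j$, $j\in\mathbb Z/q$, $q\ge2$, be disjoint full nondegenerate continua. Give $\Omega=\mathbb C\setminus\bigcup K_j$ its hyperbolic metric. Let $p:\mathbb H\to\Omega$ be the universal covering, with deck group $\Gamma$.

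Let $\gamma_j$ be the simple closed geodesic around $K_j$, and $L_j$ its length. The *funnel* of $K_j$ is the annulus between $K_j$ and $\gamma_j$. The funnels have disjoint closures. The rest of $\Omega$, the *core*, has area $2\pi(q-1)$.

A *side* is a component $I$ of the complement of the limit set in $\partial\mathbb H$. The half-plane $H(I)$ over $I$ covers the funnel of some $K_j$. These half-planes are pairwise disjoint.

The *$I$-coordinate* identifies $\mathbb H$ with the strip $0<\operatorname{Im}z<\pi$, and $I$ with $\mathbb R$. It is unique up to a real translation. In it, $H(I)=\{\operatorname{Im}z<\pi/2\}$, and the stabilizer of $I$ is generated by $z\mapsto z+L_j$. So the ideal boundary of $\Omega$ is
$$T=\bigsqcup_j T_j,\qquad T_j=\mathbb R/L_j\mathbb Z,$$
with length measure $m$. We use the same letter for a point of a side and its image in $T$.

In the $I$-coordinate, any other side $J$ is a bounded interval $(x_-,x_+)+i\pi$. Call $\sigma(I,J)=(x_-,x_+)\subset I$ its *shadow*. The shadow has length $2\log\coth(\ell/2)$, where $\ell=\operatorname{dist}(H(I),H(J))$. The *reverse* shadow $\sigma(J,I)$ therefore has the same length.

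A *class* is a $\Gamma$-orbit of ordered pairs $(I,J)$. Shadows project to disjoint intervals of $T$, one for each class.

A point $a\in I$ is *thin* if $(a-3,a+3)$ lies in a shadow $\sigma(I,J)$. In that case put $\iota(a)=a+i\pi\in J$.

**Lemma 1.** *There is an absolute integer $C_0$ such that:*

*(a) The non-thin points of $T$ have measure at most $C_0q$. At most $C_0q$ shadows in $T$ have length $\ge1$.*

*(b) The map $p$ is injective on the box $Q(I,J)=(x_-+2,x_+-2)\times(0,\pi)$.*

*(c) On $J$, length in the $J$-coordinate is at least length in the $I$-coordinate. Also $m(\iota^{-1}E)\le m(E)$ for measurable $E\subset T$.*

*Proof.* (a) Let $a\in I$ be non-thin and put $z=a+i\pi/2$. Any other side $J$ misses one of the half-lines $(a+3,\infty)+i\pi$ and $(-\infty,a-3)+i\pi$. So its harmonic measure at $z$ is smaller than $1/2$ by an absolute amount. Hence $\operatorname{dist}(z,H(J))\ge3\delta$ for an absolute $\delta>0$.

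From each such $z$, draw the segment of length $\delta$ that leaves $H(I)$ perpendicularly. These segments are disjoint, are permuted by $\Gamma$, and project into the core. They sweep out area at least $\delta$ times the measure of the non-thin set. This proves the first claim. A shadow of length $\ge1$ contains non-thin points of measure $\ge1$, which gives the second.

(b) Let $z=x+iy\in Q(I,J)$. Each boundary line of the strip has harmonic measure at least $(\sin y)/\pi$ at $z$. The part of the upper line outside $J$ has harmonic measure at most
$$\frac{\sin y}{\pi}\int_2^\infty\frac{dt}{\cosh t-1}<\frac{\sin y}{2\pi}.$$
So $I$ and $J$ are the two sides of largest harmonic measure at $z$. In particular $z$ determines $\{I,J\}$.

If $z$ and $\gamma z$ both lie in the box, then $\gamma\in\Gamma$ preserves $\{I,J\}$. It then fixes the midpoint of the common perpendicular, so $\gamma=\mathrm{id}$.

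(c) At $x+i\pi$, the ratio of the two length elements is
$$(1-e^{x_--x})^{-1}+(e^{x_+-x}-1)^{-1}\ge1 .$$
It remains to see that $\iota$ is injective. Suppose thin points $a\in I$ and $a'\in I'$ have the same image in $J$. Then $Q(I,J)$ and $Q(I',J)$ overlap. By the proof of (b), $I=I'$, and so $a=a'$. ∎

## 3. Chains

For Theorem B we must allow the critical orbit to escape after a long time. So we let the continua vary slightly.

A *chain* of period $q$ and length $n$ for $f=z^d+c$ consists of families $(K_j^t)_{j\in\mathbb Z/q}$ as in §2, for $0\le t\le n$, such that
$$0\in K^0_0,\qquad K_j^t\subset K_j^{t+1},\qquad K_j^t\text{ is a component of }f^{-1}(K_{j+1}^{t+1}).$$
A primitive renormalization gives the constant chain $K^t_j=f^j(K)$, which is all that Theorem A needs. We write $\Omega_t,\mathbb H_t,T^t,\gamma_j^t,L_j^t$ for the objects of §2 at time $t$.

The critical values of $f^r$ lie outside $\Omega_{t+r}$. So $f^r:f^{-r}(\Omega_{t+r})\to\Omega_{t+r}$ is a covering. Its domain lies in $\Omega_t$ and agrees with $\Omega_t$ near each $K^t_j$.

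By Schwarz reflection, $f$ induces analytic coverings $T_j^t\to T_{j+1}^{t+1}$. The degree is $d$ if $j=0$, and $1$ otherwise. Let $e_r(a)$ be the derivative of $f^r:T^t\to T^{t+r}$ at $a$.

An *inverse lift* of $f^r$ is a holomorphic map $\varphi:\mathbb H_{t+r}\to\mathbb H_t$ with $f^r\circ p\circ\varphi=p$. Two inverse lifts that agree at one point are equal. If $a\in I$, and $a'\in I'$ represents $f^r(a)$, there is an inverse lift that maps $I'$ homeomorphically onto $I$ and $a'$ to $a$. We call it the inverse lift *at $a$*.

In the $I'$- and $I$-coordinates, $\varphi$ extends by reflection to a self-map of $\Sigma=\{|\operatorname{Im}z|<\pi\}$ preserving $\mathbb R$. The Schwarz–Pick lemma in $\Sigma$ gives
$$e_r(a)=1/\varphi'(a')\ge1,\qquad \operatorname{Im}\varphi(z)\le\operatorname{Im}z\quad(\operatorname{Im}z>0).\tag{1}$$

Self-maps of $\Sigma$ fixing $0$ form a normal family. So for each $A$ there is $r(A)\in(0,1)$ such that:

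(2) *If $e_r(a)\le A$, then the $\varphi$-image of the upper unit half-disk at $a'$ contains the upper half-disk of radius $r(A)$ at $a$.*

**Lemma 2.** *Let $r=kq$ with $k\ge1$, and let $\varphi$ be the inverse lift at a point of $T^t_j$. Then $\operatorname{Im}\varphi\le\pi/2-\kappa$ on the line $\operatorname{Im}z=\pi/2$. Here $\kappa>0$ depends only on an upper bound for $d^kL_j^{t+r}$.*

*Proof.* Put $s=d^kL_j^{t+r}$. Then $\varphi(z+s)=\varphi(z)+L_j^t$. Since $\Omega_{t+r}\subset\Omega_t$, we have $L_j^t\le L_j^{t+r}\le s/2$.

The function $\operatorname{Im}z-\operatorname{Im}\varphi(z)$ is harmonic, nonnegative and $s$-periodic. Its mean on the line is $(1-L^t_j/s)\pi/2\ge\pi/4$. Apply Harnack's inequality. ∎

A chain is *$(\Lambda,\varepsilon)$-stationary* if, for all $j$:

- $L_j^0\le\Lambda$;
- $K_j^n\setminus K_j^0$ lies in the part $\operatorname{Im}z<\varepsilon$ of the funnel of $K_j^0$ in $\Omega_0$.

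The inclusions $\Omega_t\subset\Omega_0$ are homotopy equivalences. They identify the classes at different times. Write $\ell_t(\alpha)$ for the distance $\ell$ of the class $\alpha$ at time $t$.

**Lemma 3.** *Given $\Lambda$ and $\kappa>0$, there is $\varepsilon>0$ such that every $(\Lambda,\varepsilon)$-stationary chain satisfies, for all $s,t,j$:*

*(a) $L_j^0\le L_j^t\le2L_j^0$;*

*(b) each lift of $\gamma_j^t$ to $\mathbb H_0$ is within distance $\kappa$ of the corresponding lift of $\gamma_j^0$;*

*(c) if $\ell_t(\alpha)\le1$, then $|\ell_s(\alpha)-\ell_t(\alpha)|<\kappa$.*

*Proof.* The set $\Omega_0\setminus\Omega_t$ is at distance at least $R=\log(1/\varepsilon)$ from the core of $\Omega_0$. By the Schwarz lemma, the ratio of the metric of $\Omega_t$ to that of $\Omega_0$ is at least $1$. On the $R/2$-neighbourhood of the core it is at most $\coth(R/4)=1+o(1)$, as $\varepsilon\to0$.

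This gives (a). It also shows that $\gamma_j^t$ has $\Omega_0$-length $\lambda\le(1+o(1))L_j^0$. If a lift of $\gamma_j^t$ has a point at distance $x$ from the corresponding lift of $\gamma^0_j$, then $\sinh(\lambda/2)\ge\cosh x\,\sinh(L_j^0/2)$. So $x=o(1)$, uniformly for $L_j^0\le\Lambda$. This gives (b).

Together these estimates give $\ell_0-o(1)\le\ell_t\le(1+o(1))\ell_0+o(1)$, and (c) follows. ∎

**Theorem 4.** *There are $L_*$ and $N_*$, depending only on $d$, with the following property. For every $\Lambda$ there is $\varepsilon>0$ such that every $(\Lambda,\varepsilon)$-stationary chain of any period $q$ and length $N_*q$ has $L_j^0\le L_*$ for all $j$.*

## 4. Proof of Theorem 4

Put $L=\min_jL_j^0$. We assume that $L$ is *large*, meaning larger than finitely many constants depending only on $d$, and reach a contradiction. The number $\varepsilon$ is small in terms of $\Lambda$ and $d$. The number $N_*$ is fixed in Step 3.

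The plan is to find a long rectangle between two continua whose long sides wrap around both continua under an iterate of $f$. Packing will show that this iterate stays bounded on the rectangle. The maximum principle makes these two facts incompatible.

### Step 1. Transport

By (1), $L_i^0\le dL_{i+r}^r$ for $0\le r<q$. With Lemma 3(a), this gives
$$L\le L_j^t\le4dL\quad\text{for all }j,t.\tag{3}$$
For $r\le kq$, the map $f^r:T^t\to T^{t+r}$ is at most $d^k$-to-one. Therefore
$$m(f^{-r}E)\le d^k\,m(E),\qquad\int_{T^t}e_r\,dm\le4d^{k+1}qL.\tag{4}$$

### Step 2. Most boundary points are expanded

**Lemma 5.** *For each $A$ there is $\eta>0$ with the following property. Let $a\in\sigma(I,J)$ and $a'=f^r(a)\in\sigma(I',J')$ be thin. Suppose $e_r(a)\le1+\eta$ and $e_r(\iota a)\le A$. Then the inverse lift $\varphi$ at $a$ also maps $J'$ onto $J$.*

*Proof.* Choose the $I$- and $I'$-coordinates so that $a=a'=0$. Let $\psi$ be the inverse lift at $\iota a=i\pi$. It maps some side $J''$ onto $J$.

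The change from the $I$-coordinate to the $J$-coordinate extends by reflection to a map from $\{|z-i\pi|<3\}$ to $\Sigma$. The same holds for $I'$ and $J'$. So by (2) and the Schwarz lemma, there is a small $s=s(A)>0$ such that
$$\{|z-i\pi|<2s,\ \operatorname{Im}z<\pi\}\subset\psi(H(J'')),\qquad z':=i(\pi-s)\in H(J').$$

Now $\varphi:\Sigma\to\Sigma$ fixes $0$, and $\varphi'(0)\ge1/(1+\eta)$. As $\eta\to0$, such maps tend to the identity locally uniformly. So for small $\eta$ we have $|\varphi(z')-z'|<s$. Hence $\varphi(z')=\psi(z'')$ for some $z''\in H(J'')$.

Applying $f^r\circ p$ gives $z''=\gamma z'$ for a deck transformation $\gamma$. The half-planes are disjoint, so $\gamma J'=J''$. The inverse lifts $\varphi$ and $\psi\circ\gamma$ agree at $z'$, so they are equal. ∎

Put $n_0=2C_0$ and $\tau=n_0q$.

**Lemma 6.** *For each $\beta>0$ there is $\eta=\eta(\beta,d)>0$ such that, if $L$ is large in terms of $\beta$ and $d$, and $t+2\tau\le n$, then*
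$$m\{a\in T^t:e_\tau(a)\le1+\eta\}\le\beta qL.$$

*Proof.* Let $A$ be a constant to be chosen, and take $\eta$ from Lemma 5. Call $b\in T^s$ *bad* if it is not thin, or if $e_\tau(\iota b)>A$. By Lemma 1 and (4), the bad points of $T^s$ have measure at most
$$b_0=C_0q+4d^{n_0+1}qL/A.$$

Suppose $e_\tau(a)\le1+\eta$, and put $a_r=f^r(a)$ for $0\le r<\tau$. If $a_r$ is not bad, it lies in a shadow of length at least $6$. The class $\alpha_r$ of this shadow has $\ell_{t+r}(\alpha_r)<1/10$. By Lemma 3(c), $\ell_0(\alpha_r)<1$, so its shadow at time $0$ is longer than $1$. There are at most $C_0q$ such classes.

We claim that the classes $\alpha_r$ are distinct. Suppose $\alpha_r=\alpha_{r'}=\alpha$ with $r<r'$. Then $a_r$ and $a_{r'}$ lie on circles with the same index, so $q$ divides $r'-r$. By (1) and the chain rule, Lemma 5 applies to $f^{r'-r}$ at $a_r$. So one inverse lift $\varphi$ maps $I'$ to $I$ and $J'$ to $J$.

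Apply $\varphi$ to the common perpendicular of $H(I')$ and $H(J')$. The image has length at most $\ell_{t+r'}(\alpha)$. By Lemma 2 it starts at depth at least $\kappa=\kappa(\Lambda,d)$ inside $H(I)$. By (1) it ends in $\overline{H(J)}$. Hence
$$\ell_{t+r}(\alpha)\le\ell_{t+r'}(\alpha)-\kappa.$$
For small $\varepsilon$ this contradicts Lemma 3(c), and the claim follows.

So at least $\tau-C_0q=\tau/2$ of the points $a_r$ are bad. Summing (4) over $r$ shows that the set of such $a$ has measure at most $2d^{n_0}b_0$. This is at most $\beta qL$ when $A$ and $L$ are large. ∎

### Step 3. Most long shadows wrap

Put $\theta=1/(4C_0)$. Call a shadow in $T^0$ *long* if its length is at least $\theta L$.

By Lemma 1(a), the thin points outside long shadows have measure at most $qL/4$. For large $L$, so do the non-thin points. Thus the long shadows have total length at least $qL/2$. By (3) and Lemma 1(a), their number $\nu$ satisfies
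$$q/(8d)\le\nu\le C_0q.$$
Each circle contains at most $4d/\theta$ of them.

Divide each long shadow $\sigma$ into five equal parts. Let $\sigma^\circ$ be the closed middle part, and call the first and last parts its *ends*.

Put $\beta=\theta^2/(1280d^2)$ and take $\eta$ from Lemma 6. Fix an integer $N>4d/(\eta\beta)$. Put
$$N_*=(N+1)n_0,\qquad\Phi=f^{N\tau}.$$
Say that $\sigma$ *wraps* if $\Phi(\sigma^\circ)$ is a whole circle of $T^{N\tau}$.

**Lemma 7.** *Fewer than $\nu/4$ long shadows fail to wrap.*

*Proof.* Otherwise we can choose at least $\theta q/(128d^2)$ non-wrapping long shadows on distinct circles. Let $E_0$ be the union of their middle parts. Then $m(E_0)\ge2\beta qL$.

A covering of circles is injective on any closed interval whose image is not the whole circle. So $\Phi$ is injective on $E_0$. Put $E_i=f^{i\tau}(E_0)$. By Lemma 6 and induction, for $i<N$,
$$m(E_{i+1})=\int_{E_i}e_\tau\,dm\ge m(E_i)+\eta\beta qL.$$
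So $m(E_N)>4dqL$, contrary to (3). ∎

### Step 4. Packing

Let $\sigma=\sigma(I,J)$ be a long shadow, where $I$ belongs to $K_i^0$ and $J$ to $K_j^0$. We allow $i=j$. Put
$$E_\sigma=K_i^{N\tau}\cup K_j^{N\tau}=\Phi(K_i^0\cup K_j^0).$$
Let $g_\sigma$ be the Green function of $\mathbb C\setminus E_\sigma$ with pole at $\infty$, extended by $0$ on $E_\sigma$. Choose $v_\sigma,v'_\sigma\in E_\sigma$ at distance $\operatorname{diam}E_\sigma$.

Let $P$ consist of all the points $v_\sigma,v'_\sigma$ and the critical values of $\Phi$. Then $P$ is disjoint from $\Omega_{N\tau}$, and
$$|P|\le(2C_0+Nn_0)q.$$

For $b\in T^{N\tau}$, let $\lambda(b)$ be the area of the $p$-image of the upper unit half-disk at $b$, measured in the hyperbolic metric of $\mathbb C\setminus P$. These half-disks embed in the funnels, which are disjoint. Each point of a funnel is covered for a set of $b$ of measure at most $2$. By Gauss–Bonnet, $\mathbb C\setminus P$ has area less than $2\pi|P|$. Hence
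$$\int\lambda\,dm\le4\pi|P|.\tag{5}$$
This bound is $O(q)$, while the total boundary length is at least $qL$.

Given $A_1$ and $\lambda_1$, call $a\in T^0$ *tame* if it is thin, $e_{N\tau}(a)\le A_1$, and $\lambda(\Phi(a))\le\lambda_1$.

**Lemma 8.** *For each $A_1$ there are $\lambda_1>0$ and $C$ with the following property. If $a$ is a tame point of a long shadow $\sigma$, then the box $Q_a=(a-1,a+1)\times(0,\pi)$ contains a polygonal arc from bottom to top on which $g_\sigma\circ\Phi\circ p\le C$.*

*Proof.* By Lemma 1(b), $p$ is univalent on $Q_a$. In the domain of $\Phi$, choose an affine coordinate with $p(a+i\pi/2)=0$ and $p'(a+i\pi/2)=1$. In the range, choose one with $v_\sigma=0$ and $v_\sigma'=1$. Then $E_\sigma$ lies in the closed unit disk.

*The arc.* Let $S=[a-\frac12,a+\frac12]+i\pi/2$. By Koebe's theorem there is an absolute $R_0\ge1$ such that $p(S)\subset B(0,R_0)$, and $p(S)$ is at distance at least $1/R_0$ from $\mathbb C\setminus\Omega_0$. Fix $R>R_0e^{\pi^2}$.

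The vertical segments from $S$ to the bottom of $Q_a$ form a family of extremal length $\pi/2$. Their images start on $p(S)$ and accumulate on $K_i^0$. They cannot all cross a given round annulus with ratio of radii $R/R_0$, since its modulus exceeds $\pi/2$.

Using the annulus $R_0<|z|<R$, we see that one image stays in $B(0,R)$. Using the annulus $1/R<|z-y|<1/R_0$ with $y\in K_i^0$, we see that $\operatorname{diam}K_i^0\ge1/R$.

The same argument applies to the top of $Q_a$. Join the two segments along $S$. This gives an arc whose $p$-image lies in $B(0,R)$. Both $K_i^0$ and $K_j^0$ meet $\overline{B(0,R)}$.

*The set $Y=\Phi^{-1}(P)$ is sparse here.* The map $\Phi:\mathbb C\setminus Y\to\mathbb C\setminus P$ is a covering, hence a local isometry. By (2), the $p$-image of the half-disk of radius $r(A_1)$ at $a$ has area at most $\lambda_1$ in $\mathbb C\setminus Y$. By Koebe's theorem, this image contains a round disk $D\subset B(0,R_1)$ of radius $1/R_1$, where $R_1=R_1(A_1)\ge R$.

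Suppose $Y$ has two points $y,y'\in B(0,10R_1)$ with $|y-y'|\ge1/(10R)$. The hyperbolic density of $\mathbb C\setminus Y$ is at least that of $\mathbb C\setminus\{y,y'\}$. So the area of $D$ is bounded below in terms of $A_1$. Choose $\lambda_1$ smaller than this bound. Then $Y\cap B(0,10R_1)$ lies in a closed disk $D_0$ of radius $1/(10R)$.

*The map $\Phi$ is bounded here.* It omits $0$ and $1$ on $W=B(0,10R_1)\setminus D_0$. The continuum $K_i^0$ contains two points of $B(0,R+1)$ at distance $1/(2R)$. One of them, $z_0$, lies outside the doubled disk $2D_0$. Also $|\Phi(z_0)|\le1$.

One of the circles $|z|=3R_1$ and $|z|=5R_1$ misses $2D_0$. All its points are at bounded hyperbolic distance from $z_0$ in $W$. By Schottky's theorem, $|\Phi|\le C_1(A_1)$ on this circle. Since $\Phi$ is a polynomial, the same bound holds on $B(0,R)$.

*The Green function.* The first paragraphs gave $\operatorname{dist}(K_i^0,K_j^0)\le2R^2\operatorname{diam}K_i^0$. This inequality persists for the larger continua $K_i^{N\tau}$ and $K_j^{N\tau}$. So in the range coordinate, one of them has diameter at least $1/(2+2R^2)$. Thus the capacity of $E_\sigma$ is at least $1/(8+8R^2)$. The lemma now follows from
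$$g_\sigma(w)\le\log(1+|w|)-\log\operatorname{cap}E_\sigma.\qquad∎$$

By Lemma 1(a), (4) and (5), the points of $T^0$ that are not tame have measure at most
$$C_0q+\frac{4d^{Nn_0+1}qL}{A_1}+\frac{4\pi d^{Nn_0}|P|}{\lambda_1}.$$
Choose $A_1=A_1(d)$ so that the middle term is at most $\theta qL/(160d)$. Take $\lambda_1$ from Lemma 8. For large $L$, the sum is less than
$$\frac{\theta qL}{80d}\le\frac\nu2\cdot\frac{\theta L}5.$$
So fewer than $\nu/2$ long shadows have an end with no tame point.

### Step 5. The contradiction

By Lemma 7 and Step 4, there is a long shadow $\sigma=\sigma(I,J)$ such that both $\sigma$ and its reverse wrap, and both ends of $\sigma$ contain tame points. Call these points $a_1<a_2$.

In the $I$-coordinate put $u=g_\sigma\circ\Phi\circ p$. This function is nonnegative and subharmonic, and it extends continuously by $0$ to $I$ and $J$. By Lemma 8 and the maximum principle, $u\le C$ on $[a_1+1,a_2-1]\times[0,\pi]$.

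So $u$ is at most $C$ times the harmonic measure of the vertical sides of this rectangle. Expanding that harmonic measure in a sine series gives
$$u(x+iy)\le C'e^{-\theta L/5}\sin y\qquad(x\in\sigma^\circ),$$
with $C'=C'(d)$. Hence the flux of $u$, that is, the integral of its inward normal derivative, through $\sigma^\circ\cup(\sigma^\circ+i\pi)$ is at most $8dLC'e^{-\theta L/5}$.

We now bound this flux from below. By reflection symmetry, the midpoint of the reverse shadow lies directly above the midpoint of $\sigma$. By Lemma 1(c), its middle part lies in $\sigma^\circ+i\pi$. So $\Phi$ maps $\sigma^\circ$ onto $T_i^{N\tau}$, and $\sigma^\circ+i\pi$ onto $T_j^{N\tau}$.

The flux of $g_\sigma$ through $T_i^{N\tau}\cup T_j^{N\tau}$ is $2\pi$, and flux is conformally invariant. Therefore
$$2\pi\le8dLC'e^{-\theta L/5}.$$
This is false for large $L$. So $L$ is bounded in terms of $d$, and (3) proves Theorem 4. ∎

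## 5. Proof of Theorem A

A *primitive restriction* of period $q$ is a polynomial-like map $F=f^q:U\to V$ of degree $d$ between Jordan disks such that:

- $0$ and $F(0)$ lie in $U$;
- the disks $U_j=f^j(U)$, $1\le j\le q$, have disjoint closures.

Its filled Julia set $K(F)$ may be disconnected. Write $\operatorname{mod}F=\operatorname{mod}(V\setminus\overline U)$. Passing to a smaller polynomial-like map of the same degree does not change $K(F)$.

**Proposition 9.** *There is $\mu_*=\mu_*(d)>0$ with the following property. For every $\Lambda$ there is $\varepsilon>0$ such that every $(\Lambda,\varepsilon)$-stationary chain of length $N_*q$ with $f^q(0)\in K_0^0$ yields a primitive restriction $F:U\to V$ with*
$$K_0^0\subset U,\qquad K_0^q\subset V,\qquad\operatorname{mod}F\ge\mu_*.$$

*Proof.* By Theorem 4 and Lemma 3(a), $L_j^t\le2L_*$. Let $V_j^t$ be the disk bounded by $\gamma_j^t$, and put $V=V_0^q$. For $0\le j\le q$, let $U_j$ be the component of $f^{-(q-j)}(V)$ containing $K_j^j$. Put $U=U_0$.

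By (1), $U_j\subset V_j^j$. By the collar lemma, the geodesics $\gamma_j^0$ have disjoint collars of width depending only on $L_*$. So by Lemma 3(b), the closures of $U_1,\dots,U_q$ are disjoint for small $\varepsilon$.

Work in the funnel coordinate of $K_0^0$. By Lemma 2, $\partial U$ lies in $\operatorname{Im}z\le\pi/2-\kappa$, where now $\kappa$ depends only on $d$. By Lemma 3(b), $\partial V$ is within distance $\kappa/2$ of $\gamma_0^0$ for small $\varepsilon$. So the annulus
$$\pi/2-\kappa<\operatorname{Im}z<\pi/2-\kappa/2$$
separates $\overline U$ from $\partial V$. Its modulus is at least $\mu_*:=\kappa/(2L_*)$. ∎

The constant chain of a primitive renormalization is $(\Lambda,\varepsilon)$-stationary for some $\Lambda$ and all $\varepsilon$. The resulting map $F$ has filled Julia set $K$, because $K$ is a full, completely invariant continuum. This proves Theorem A. ∎

## 6. Proof of Theorem B

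Now $d=2$. Put $\mu=\mu_*/2$. We first show that the modulus bound improves by itself for maps with nearly connected Julia set. Then we apply the maximum principle in the parameter.

### 6.1. Compactness

For a primitive restriction $F$ of $f_c$, put $a=(f_c^{q-1})'(c)$, which is nonzero. Normalize $F$ by
$$\hat F(z)=aF(z/a)=\hat F(0)+z^2+O(z^4),\qquad\hat F:\hat U\to\hat V.$$
Then $z^2=h(\hat F(z))$, where $h$ is univalent on $\hat V$ with derivative $1$ at $\hat F(0)$.

If $\operatorname{mod}F\ge\mu$, then $\hat U$ has bounded hyperbolic diameter in $\hat V$. Koebe's theorems give absolute constants $r_0$ and $C$ with
$$B(0,r_0)\subset\hat U,\qquad|z|^2\le C\,|\hat F(z)-\hat F(0)|\ \text{ whenever }\hat F(z)\in\hat U.\tag{6}$$
For the first claim, let $r=\operatorname{dist}(\hat F(0),\partial\hat V)$. Then $\hat U$ contains $B(0,\sqrt r/2)$ and has diameter $O(r)$, so $r$ is bounded below.

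By (6), there is an absolute $\rho>2$ such that $K(\hat F)\subset B(0,\rho)$ whenever $K(\hat F)$ is connected.

Let $\mathcal Q$ be the set of primitive restrictions, of all periods, with $\operatorname{mod}F\ge\mu$ and $|\hat F(0)|\le2\rho$. By (6), the sets $K(\hat F)$ for $F\in\mathcal Q$ are uniformly bounded.

The Carathéodory kernel theorem, applied to the maps $h$, gives the usual compactness property (compare [McM, Theorem 5.8]). Every sequence in $\mathcal Q$ has a subsequence along which $\hat F_n$ converges to a map $G$. This limit is either a quadratic polynomial or a quadratic-like map of modulus at least $\limsup\operatorname{mod}F_n$. If $z_n\to z$, and $z_n,\hat F_n(z_n)\in\hat U_n$, then $z$ lies in the domain of $G$.

Call $F\in\mathcal Q$ *$N$-trapped* if $\hat F^i(0)\in\hat U\cap B(0,\rho)$ for $1\le i\le N$. A limit $G$ has connected Julia set exactly when, for each $N$, the maps $F_n$ are eventually $N$-trapped.

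Finally we locate the parameters. Let $F\in\mathcal Q$ have period $q$. Since $c\notin V$, (6) gives $|ac|\ge r_0$. So $|f_c^q(0)|\le2\rho|c|/r_0$. But $|f_c^q(0)|\ge|c|^2-|c|$ when $|c|\ge2$. Hence $|c|$, $|f_c^q(0)|$ and $1/|a|$ are bounded by absolute constants. It follows that $c$ lies in the Jordan disk
$$\Delta_q=\{c:g_{\mathcal M}(c)<C_2\,2^{-q}\}\supset\mathcal M,\tag{7}$$
where $g_{\mathcal M}$ is the Green function of $\mathcal M$ and $C_2$ is absolute.

### 6.2. Self-improvement

**Lemma 10.** *There is $N_1\ge2$ with the following property. For every $N_1$-trapped $F\in\mathcal Q$, the same iterate $f_c^q$ has a primitive restriction $F'\in\mathcal Q$ with $\operatorname{mod}F'\ge2\mu$, such that $F$ and $F'$ have a common quadratic-like restriction.*

*Proof.* It suffices to prove this for large $n$ along a sequence with $\hat F_n\to G$ and $K(G)$ connected. After restricting, we may assume that all $\hat F_n$ have the same range $\hat V$, compactly contained in the range of $G$, and have modulus at least $\mu/2$.

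Fix $s>N_*$, take $n$ large, and write $F=F_n$. The sets $D_i=F^{-i}(\overline V)$, $i\le s$, are nested closed Jordan disks containing $0$ and $F(0)$ in their interiors. For $1\le j\le q$, let $\omega_j:\overline V\to\overline{U_j}$ be the inverse of $f^{q-j}$. Put
$$K_j^t=\omega_j\big(D_{s-\lceil(t-j+1)/q\rceil}\big),\qquad0\le t\le N_*q,$$
where the index $j=q$ stands for $0$. This is a chain. It has $K_j^0=\omega_j(D_s)$ and $K_j^{N_*q}=\omega_j(D_{s-N_*})$.

The annulus $U_j\setminus K_j^0$ lies in $\Omega_0$ and has modulus at least $\mu/2$. So $L_j^0\le\Lambda:=2\pi/\mu$. Take $\varepsilon$ for this $\Lambda$ from Proposition 9.

Let first $s$ and then $n$ be large. In the normalized coordinate, both $D_s$ and $D_{s-N_*}$ are then as close as we like to $K(G)$ in the Hausdorff metric. By Beurling's estimate, the harmonic measure of $\partial D_s$ in $V\setminus D_s$ exceeds $1-\varepsilon/\pi$ on $D_{s-N_*}\setminus D_s$. The maps $\omega_j$ carry this estimate to each $U_j\setminus K_j^0$.

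Lift this annulus next to a side $I$ of $K_j^0$. By the maximum principle, the harmonic measure is at most $1-\operatorname{Im}z/\pi$ in the $I$-coordinate. So the chain is $(\Lambda,\varepsilon)$-stationary.

Proposition 9 now gives $F'$. The common restriction is $\operatorname{int}D_s\to\operatorname{int}D_{s-1}$. ∎

### 6.3. Detecting trapped maps

Let $y$ range over the fixed points of $\hat F^k$, and define
$$u_k(F)=\max_y\log\frac{\varepsilon_0}{|y|},\qquad v_k(F)=\max_y\log\frac{1+\varepsilon_k}{|(\hat F^k)'(y)|}.$$

**Lemma 11.** *There are absolute positive constants $\varepsilon_0,\varepsilon_1,\varepsilon_2,\dots$, $c_0$ and $k_0$ such that, for $F\in\mathcal Q$:*

*(a) if $u_k(F)>0$ or $v_k(F)>0$ for some $k$, then $F$ is $N_1$-trapped;*

*(b) if $K(F)$ is connected, then $u_k(F)\ge c_0$ or $v_k(F)\ge c_0$ for some $k\le k_0$.*

*Proof.* (a) Let $\hat F_n\to G$. If points of $K(\hat F_n)$ tend to $0$, then $0\in K(G)$. If $k$ is fixed and the maps $\hat F_n^k$ have fixed points with multipliers of modulus at most $1+o(1)$, then $G$ has a non-repelling cycle. In both cases $K(G)$ is connected, so $F_n$ is eventually $N_1$-trapped. Compactness gives $\varepsilon_0$ and each $\varepsilon_k$.

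(b) Let $\hat F_n\to G$, where each $K(F_n)$ is connected. Then $0\in K(G)$. If $0$ is in the Julia set of $G$, then $G$ has a periodic point with $|y|<\varepsilon_0$. Otherwise $K(G)$ has interior, and $G$ has a non-repelling cycle, by straightening and the classification of Fatou components.

Periodic points persist under perturbation. So for some $k$, either $\liminf u_k(F_n)>0$ or $\liminf v_k(F_n)>0$. Compactness gives $c_0$ and $k_0$. ∎

### 6.4. Counting centres

We use these standard facts [DH1, DH2, L2].

- The parameters with a primitive renormalization of period $q$ form finitely many disjoint *primitive copies* $\mathcal M'$.
- Each copy is the connectedness locus of a holomorphic family of quadratic-like restrictions of $f_c^q$. Straightening maps it homeomorphically onto $\mathcal M$. Its boundary is connected and lies in $\partial\mathcal M$.
- The small filled Julia set of a renormalization is determined by $c$ and $q$ [McM, Theorem 7.1].
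- All roots of $c\mapsto f_c^n(0)$ are simple (Gleason's lemma).

Given a primitive restriction $F$, choose a homeomorphism $\xi$ supported in $V$ with $\xi(F(0))=0$. Then $\xi\circ f_c$ is a branched covering whose critical point $0$ has period $q$. Call its Thurston equivalence class the *type* of $F$.

By the Alexander trick, the type does not depend on $\xi$. So two maps with a common quadratic-like restriction have the same type. The type is also unchanged when $c$ is perturbed with $V$ fixed, since the coverings then vary continuously.

Hence all renormalizations in a copy $\mathcal M'$ have the same type, namely the class of the polynomial at its centre. By Thurston's uniqueness theorem [DH3], different copies have different types.

Fix a copy $\mathcal M'$ of period $q$. Let $\mathcal Q'\subset\mathcal Q$ consist of the maps of its type. Let $Z_k$ be the set of parameters of those $F\in\mathcal Q'$ for which $F^k(0)=0$. Such maps have connected Julia sets, so $Z_k\subset\mathcal M'$. Straightening is injective on $\mathcal M'$, so
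$$|Z_k|\le2^{k-1}.\tag{8}$$

### 6.5. The maximum principle

Let $g(\cdot,z)$ be the Green function of $\Delta_q$ with pole at $z$.

**Lemma 12.** *Let $w$ be $u_k$ or $v_k$. Every $F\in\mathcal Q'$ with parameter $c\notin Z_k$ satisfies*
$$\Psi(F):=w(F)-(k+1)\sum_{z\in Z_k}g(c,z)\le0.$$

*Proof.* Suppose $\sup\Psi\in(0,\infty]$. Take $F_n\in\mathcal Q'$, with parameters $c_n\to c$, such that $0<\Psi(F_n)\to\sup\Psi$. Then $w(F_n)>0$, so $F_n$ is $N_1$-trapped.

By Lemma 10 we may assume $\operatorname{mod}F_n\ge2\mu$. This changes neither the type nor $w$. So the new maps are also $N_1$-trapped, by Lemma 11(a).

Pass to a limit. Since $q$ is fixed, the factors $a(c_n)$ converge to a finite nonzero number. The ranges $V_n$ omit $c_n$. So the limit is a quadratic-like restriction $G$ of $f_c^q$, of modulus at least $2\mu$. Since $N_1\ge2$, its domain contains $G(0)$, and $|\hat G(0)|\le\rho$.

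Shrink its range slightly to a Jordan disk $V$, keeping the modulus above $\mu$ and keeping $G(0)$ in the new domain $U$. The sets $f_c^j(\overline U)$, $1\le j\le q$, are disjoint. Indeed, a common point of two of them would lie in two of the disks $f_{c_n}^j(U_n)$ for large $n$.

Keeping $V$ fixed, we get a holomorphic family $F_b\in\mathcal Q$ for $b$ near $c$. For large $n$, the member at $b=c_n$ is a restriction of $F_n$. So the family lies in $\mathcal Q'$, and $\Psi(F_{c_n})=\Psi(F_n)$.

Suppose $F_c^k(0)=0$. Then $c\in Z_k$. By Gleason's lemma, the fixed point of $F_b^k$ near $0$ has a simple zero at $b=c$. Its multiplier vanishes there to order at most $k$. So
$$w(F_b)\le k\log\frac1{|b-c|}+O(1).$$
Then $\Psi(F_n)\to-\infty$, a contradiction.

So $F_c^k(0)\ne0$. Near $c$, the function $w(F_b)$ is then the logarithm of the largest modulus of a root of a monic polynomial with holomorphic coefficients. It is therefore continuous and subharmonic. In particular $c\notin Z_k$, as otherwise again $\Psi(F_n)\to-\infty$.

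Thus $\Psi(F_b)$ is subharmonic near $c$ and attains $\sup\Psi$ at $c$. So it is constant near $c$.

This argument applies to every maximizing sequence. It shows that the set of parameters at which $\sup\Psi$ is attained is nonempty, closed and open in $\mathbb C$. But this set is bounded by (7), a contradiction. ∎

### 6.6. Conclusion

Let $Z=\bigcup_{k\le k_0}Z_k$. By (8), $|Z|\le2^{k_0}$.

Take $x\in\partial\mathcal M'\setminus Z$. By Theorem A, $x$ is the parameter of some $F\in\mathcal Q'$ with connected Julia set. By Lemmas 11(b) and 12, there is $z\in Z$ with
$$g(x,z)\ge\frac{c_0}{(k_0+1)2^{k_0}}.$$
So $x$ and $z$ are at bounded hyperbolic distance in the disk $\Delta_q$. By Koebe's theorem, $|x-z|\le C_3\operatorname{dist}(x,\partial\Delta_q)$, with $C_3$ absolute.

Put $r_q=\max_{x\in\partial\mathcal M}\operatorname{dist}(x,\partial\Delta_q)$. The disks $\Delta_q$ decrease to $\mathcal M$, so $r_q\to0$ by compactness of $\partial\mathcal M$.

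The connected set $\partial\mathcal M'\subset\partial\mathcal M$ is covered by at most $2^{k_0}$ closed disks of radius $C_3r_q$. Therefore
$$\operatorname{diam}\mathcal M'\le2^{k_0+1}C_3\,r_q=:\delta_q.$$
This proves Theorem B. ∎

## 7. Proof of Corollary C

The parameter $c$ lies in a nested sequence of primitive copies whose periods tend to infinity. By Theorem B, their intersection is $\{c\}$. If a nest of copies shrinks to a point, then $\mathcal M$ is locally connected at that point. This criterion goes back to Douady and Hubbard; see [CS, Proposition 4.3].

In Theorem A, the annulus $V\setminus K$ is disjoint from the postcritical set, because the other small Julia sets lie outside $V$. So the bounds are *unbranched*. An infinitely renormalizable quadratic polynomial with unbranched a priori bounds at infinitely many levels has a locally connected Julia set [J].

Finally, MLC holds at parameters that are not infinitely renormalizable [H], and at infinitely renormalizable parameters with bounded relative periods [DL1]. This gives the last statement. ∎
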